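\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{quest}[prop]{Question}
\newcommand{\RR}{\mathbf{R}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[PSC manifolds and pieces with finite fundamental group]{Decomposing manifolds with positive scalar curvature into pieces with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
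We prove that every closed, oriented, topologically PSC manifold of dimension $5$, $6$ or $7$ has a PSC metric in which it is cut, by orthogonal hypersurfaces with product collars, into pieces with finite fundamental group. In dimension $4$ this holds after connected sum with copies of $\SS^2\times\SS^2$, which answers a question of Bamler, Li and Mantoulidis up to stabilization.
\end{abstract}

\maketitle

\section{Introduction}

Call a manifold \emph{topologically PSC} if it admits a metric of positive scalar curvature (PSC). By Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL}, this property survives surgeries of codimension at least $3$. Bamler, Li and Mantoulidis asked whether, conversely, such surgeries generate all topologically PSC $n$-manifolds from simple ones \cite[Question 1.2]{BLM}. For oriented $3$-manifolds they do, and the simple pieces are the spherical space forms.

The main theorem of \cite{BLM} concerns $n=4$. It states that a closed, oriented, topologically PSC $4$-manifold $M$ results, by $0$- and $1$-surgeries, from a topologically PSC orbifold $M'$ with isolated singularities, $b_1(M')=0$ and $b_2(M')\le b_2(M)$. Here a $0$-surgery may join two orbifold points by a neck $\SS^3/\Gamma\times[0,1]$. The full analog of the $3$-dimensional picture is left there as a problem:

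\begin{quest}[{\cite[Question 1.7]{BLM}}]\label{q:blm}
Can $M'$ be chosen so that each of its components has finite orbifold fundamental group?
\end{quest}

We show that it can after stabilization, with no assumption on $\pi_1(M)$.

\begin{theo}\label{t:4d}
Let $M$ be a closed, connected, oriented, topologically PSC $4$-manifold. For some $r\ge0$, the manifold $M\# r(\SS^2\times\SS^2)$ is obtained by $0$- and $1$-surgeries from a closed, oriented, topologically PSC orbifold $M'$ with isolated singularities, each of whose components has finite orbifold fundamental group. These finite groups inject into $\pi_1(M)$.
\end{theo}

This follows from a structure theorem that also covers the next three dimensions, where no stabilization is needed.

\begin{defi}[Wall system]
A \emph{wall system} on a Riemannian manifold $(M^n,g)$ is a finite family of possibly disconnected hypersurfaces $\Sigma_j=\partial\Omega_j$, bounding smooth domains, such that:
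\begin{itemize}
\item each $\Sigma_j$ has a tubular neighborhood, its \emph{collar}, that is a Riemannian product $\Sigma_j\times(-a_j,a_j)$ with coordinate $t_j$;
\item $\nabla t_i\perp\nabla t_j$ wherever two different collars overlap.
\end{itemize}
For a set $I$ of indices put $\Sigma_I=\bigcap_{i\in I}\Sigma_i$, with $\Sigma_\emptyset=M$. The components of $\Sigma_I\setminus\bigcup_{j\notin I}\Sigma_j$ are the \emph{cells} of dimension $n-|I|$.
\end{defi}

\begin{theo}\label{t:main}
Let $M$ be a closed, connected, oriented, topologically PSC $n$-manifold.
\begin{enumerate}
\item[(a)] If $5\le n\le7$, then $M$ has a PSC metric with a wall system all of whose cells have finite fundamental group. For cells of dimension at least $4$, this group injects into $\pi_1(M)$.
\item[(b)] If $n=4$, the same is true of $M\#r(\SS^2\times\SS^2)$ for some $r\ge0$.
\end{enumerate}
\end{theo}

Thus the manifold is glued from Riemannian products of a $k$-dimensional box with a compact PSC manifold with corners $F^{n-k}$ that has finite fundamental group. Necessarily $k\le n-2$. If $F$ is a sphere and $k\ge1$, such a block is what a surgery of codimension $n-k+1\ge3$ glues in. The orbifold $0$-surgeries of \cite{BLM} are the case $F=\SS^3/\Gamma$, $k=1$.

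\begin{rema}
Orientability is used only for the $3$-dimensional cells. Without it, their fundamental groups have finite image in $\pi_1(M)$, and the rest of Theorem \ref{t:main} is unchanged. The bound $n\le7$ comes from the regularity of minimizing hypersurfaces.
\end{rema}

\begin{rema}\label{r:gap}
We do not use the main theorem of \cite{BLM}, because one step of its proof, as given in arXiv:2206.09335, appears to fail. Step I there asserts that surjectivity of $H_3(\partial(M\setminus\Sigma))\to H_3(M\setminus\Sigma)$ survives the $2$-surgeries on the necks of $\Sigma$. Take $M=\SS^2\times T^2$ and $\Sigma=\SS^2\times\SS^1$, for which this map is onto. The $2$-surgery produces $\#2(\SS^1\times\SS^3)$ and turns $\Sigma$ into a single nonseparating $\SS^3$. The procedure therefore ends with $\SS^1\times\SS^3$, which has $b_1=1$. One can repeat it, but we know no reason why the repetition should stop in general.

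Theorem \ref{t:4d} gives $b_1(M')=0$ after stabilization. For $r=0$ we prove neither this nor the finiteness in Question \ref{q:blm}. What our argument gives for $r=0$ is recorded in Remark \ref{r:unstable}.
\end{rema}

The closest earlier results, besides \cite{BLM}, are the following. Chodosh--Li \cite{CL} and Chodosh--Li--Liokumovich \cite{CLL} used Gromov's $\mu$-bubbles \cite{Gr} to study aspherical and sufficiently connected PSC manifolds of dimensions $4$ and $5$. Recent preprints of OpenAI prove rational inessentiality \cite{O1} and a codimension-two Urysohn width bound \cite{O2,O3} in all dimensions; see also \cite{MWXYZ}. They enlarge the metric along solutions of equations of Jang type (cf.\ \cite{SY2}), and \cite{O2} then cuts along hypersurfaces and attaches product cylinders. From these papers we take the curvature formula \eqref{e:lapse}, the use of a right-hand side with poles, and the idea of paying for the loss of curvature with a telescoping trace, up to a logarithm. Their deformation treats one function after another, so on the universal cover it does not commute with deck transformations. We need a deformation that descends to $M$.

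The proof goes as follows. We first stretch the universal cover equivariantly, keeping a weighted scalar curvature positive. To do so we remove a codimension-two skeleton from $M$. The complement has free fundamental group, so the sheets of its universal cover can be ordered, and the resulting system of equations is locally triangular. Varying the skeleton reaches all curves. In the stretched metric, $\mu$-bubbles give a wall system whose cells have finite image in $\pi_1(M)$. We subdivide the $3$-dimensional cells along their necks, and kill the kernels in the larger cells by $1$-surgeries. This adds summands $\SS^2\times\SS^{n-2}$, which for $n\ge5$ can be removed while keeping a wall system with the same properties.

The case that remains is:

\begin{quest}
Does Theorem \ref{t:main}(b) hold with $r=0$?
\end{quest}

\textit{Organization of the paper}. Section \ref{s:warm} explains how a wall system gives a surgery decomposition in dimension $4$. Section \ref{s:stretch} contains the stretching argument. Theorems \ref{t:main} and \ref{t:4d} are proved in Sections \ref{s:main} and \ref{s:4d}. Three analytic lemmas are proved in the appendix.

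\section{Warmup: from walls to surgeries in 4D}\label{s:warm}

We begin with two operations on wall systems. Collars will be shrunk without comment. A function is \emph{adapted} if it is independent of $t_j$ on the $j$th collar for all $j$, and a submanifold is \emph{vertical} if it is tangent to $\partial_{t_j}$ there.

We may \emph{lengthen} a collar by replacing $dt_j^2$ with $b(t_j)^2dt_j^2$, where $b\ge1$ and $b=1$ near the ends. This does not change the curvature, nor the gradient or Laplacian of an adapted function.

We may also \emph{insert a cylinder} along a closed vertical hypersurface $\Sigma=\partial\Omega$. Write $g=dr^2+\gamma_r$ near $\Sigma$, with $r<0$ inside $\Omega$, and replace this metric by
\begin{equation}\label{e:insert}
\hat g=d\tau^2+\gamma_{r(\tau)}.
\end{equation}
Here $r(\tau)$ is smooth and odd, $r=0$ on $[0,L]$, and $r'$ increases from $0$ to $1$ on a short interval $[L,L+\sigma]$ and then stays equal to $1$. The collapse $(y,\tau)\mapsto(y,r(\tau))$ is smooth, $1$-Lipschitz and homotopic to a diffeomorphism. Since $\Sigma$ is vertical, the preimages of the old walls and $\{\tau=0\}$ form a wall system.

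\begin{lemm}[Neck lemma]\label{l:neck}
For $k\ge1$ there are metrics on $\RR^k$, Euclidean outside a compact set, for which the coordinate hyperplanes and the boundary $Q$ of a convex neighborhood $D$ of $0$ form a wall system. Their curvature can be made arbitrarily small and the collar of $Q$ arbitrarily long.
\end{lemm}

\begin{proof}
Let $\psi\ge0$ be smooth, even, convex, proper and zero near $0$. Then $Q=\{\sum_i\psi(x_i)=1\}$ is vertical. Insert a cylinder along it and rescale.
\end{proof}

In a PSC wall system, a neighborhood of $\Sigma_I$ is the product of the PSC manifold $\Sigma_I$ with a box in $\RR^{|I|}$, as large as we like after lengthening. So we can put such a neck into the box and keep the metric PSC.

\begin{prop}\label{p:4d}
Let $M$ be a closed, oriented $4$-manifold with a PSC metric and a wall system whose $3$-dimensional cells have finite fundamental group. Then $M$ is obtained by $0$- and $1$-surgeries from a closed, oriented PSC orbifold $M'$ with isolated singularities. The components of $M'$ correspond to the $4$-dimensional cells $X$, and have orbifold fundamental groups $\pi_1(X)$.
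\end{prop}

\begin{proof}
No three walls meet, and each $2$-dimensional cell $S$ is a PSC $2$-sphere. Its metric is isotopic to a round one through PSC metrics, so it bounds a PSC ball $B^3$ that is a product near the boundary. Apply Lemma \ref{l:neck} with $k=2$ and replace $S\times D$ by the Riemannian product $B^3\times Q$. This is a $2$-surgery, and the result is PSC.

Each of the four half-walls that ended on $S$ is now closed off by a ball $B^3\times\{\mathrm{pt}\}$. After doing this for all $S$, the $3$-dimensional cells have become disjoint closed PSC hypersurfaces with product collars and finite fundamental groups. By Perelman's theorem they are space forms $\SS^3/\Gamma$, and by \cite{BK} their metrics are isotopic to round ones through PSC metrics. Cut along them. On each side, attach a PSC cylinder realizing the isotopy and then a PSC cap $B^4/\Gamma$. This gives $M'$, and reversing the two steps recovers $M$ by $0$- and $1$-surgeries.

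Up to collars, the regular part of a component of $M'$ is a cell $X$ with copies of $B^3\times[0,1]$ attached along $\SS^2\times[0,1]$. Its fundamental group is $\pi_1(X)$.
\end{proof}

\section{Stretching the universal cover}\label{s:stretch}

For a metric $g$ and a function $f$, write
\[R_f=R_g+2\Delta f-|\nabla f|^2.\]
If a smooth positive measure $\mu$ is fixed and $f$ is defined by $\mu=e^{-f}dV_g$, we write $R^\mu(g)$ for $R_f$, and $\Div_\mu X=\Div X-X(f)$.

In this section $(M^n,g_0)$ is closed and connected, $n\ge3$, $R_{g_0}\ge2\lambda>0$, and $\pi_1(M)$ is infinite. We fix $\mu=dV_{g_0}$ and a ball $A=\bar B(o,D_0)$ in the universal cover $\tilde M$ that maps onto $M$.

\begin{prop}\label{p:stretch}
There is a closed set $B\subset\tilde M$ with bounded complement such that, for every $L$, some smooth metric $g$ on $M$ has $R^\mu(g)>\lambda$ and $\dist_g(A,B)>L$.
\end{prop}

An \emph{ordered covering} is a covering $Y$ of an open subset of $M$ with a locally constant linear order on its fibers. We pull back metrics and $\mu$ to $Y$ without changing notation. Fix $\alpha\in(0,1)$. The next lemma is proved in Appendix \ref{s:tech}.

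\begin{lemm}[Local stretching lemma]\label{l:local}
There are absolute constants $C_*,G_*$ with the following property. Let $G\ge G_*$, $1\le\ell\le G$ and $\eta=G^{-20}$. Let $g_1\le g$ be $C^{2,\alpha}$ metrics on $M$, and let $Y$ be an ordered covering. Suppose that:
\begin{itemize}
\item $\zeta:Y\to[0,1]$ is smooth, $|d\zeta|_{g_1}\le G$, and $\supp\zeta$ is compact and meets each fiber in at most $G$ points;
\item $\rho:Y\to\RR$ is smooth and $|d\rho(v)|\le(1-2\eta)|v|_g+8\eta|v|_{g_1}$ for all $v$.
\end{itemize}
Then there are a $C^{2,\alpha}$ metric $g'\ge g$ on $M$ and a $C^3$ function $u$ on $\{\zeta>0\}$ such that $|u-\rho|\le\frac\pi2\eta\ell$, $|du|_{g'}\le1$ on $\{\zeta=1\}$, and
\begin{equation}\label{e:loss}
R^\mu(g')\ge R^\mu(g)-C_*\frac{\log G}{\ell^2}\big(\tr_gg_1-\tr_{g'}g_1\big)-G^{-6}\eta .
\end{equation}
\end{lemm}

The coverings to which it is applied come from the next lemma.

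\begin{lemm}[Covering lemma]\label{l:cover}
There is $C=C(M,g_0)$ such that for each $\ell\ge1$ there are at most $e^{C\ell}$ simply connected ordered coverings $Y_i$, with base points over the image of $o$, and smooth compactly supported $\zeta_i:Y_i\to[0,1]$, such that:
\begin{enumerate}
\item[(a)] $|d\zeta_i|_{g_0}\le e^{C\ell}$, and $\supp\zeta_i$ meets each fiber in at most $e^{C\ell}$ points;
\item[(b)] every based path in $M$ of $g_0$-length at most $\ell$ has, for some $i$, a based lift contained in $\{\zeta_i=1\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $Z$ be the $(n-2)$-skeleton of a smooth triangulation. Then $M\setminus Z$ retracts onto the dual graph, so its fundamental group is free. Free groups have bi-invariant orders, so the universal cover of $M\setminus Z$ is an ordered covering.

Choose diffeomorphisms $\Phi_a$ of $M$, depending smoothly on $a$ in a closed Euclidean ball, such that $a\mapsto\Phi_a^{-1}(x)$ is a submersion for each $x$. Put $Z_a=\Phi_a(Z)$ and $\delta_a=\min\{\dist_{g_0}(\cdot,Z_a),r_0\}$, with $r_0$ less than the injectivity radius. Since $Z$ has codimension two, $\int\delta_a(x)^{-1}da\le C$ for all $x$.

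Let $c:[0,\ell]\to M$ have speed at most $1$. By Fubini's theorem, for some $a$,
\begin{equation}\label{e:qh}
\int_0^\ell\frac{dt}{\delta_a(c(t))}\le C\ell .
\end{equation}
Then $\log\delta_a(c(t))$ is at least $-\log C$ somewhere and has total variation at most $C\ell$. So $\delta_a\ge e^{-C\ell}$ along $c$, with a larger $C$. As $\delta_a$ is Lipschitz in $a$, we may take $a$ from a fixed net of at most $e^{C\ell}$ points, at the cost of doubling the constant in \eqref{e:qh}.

For each $a$ in the net with the base point outside $Z_a$, give the universal cover of $M\setminus Z_a$ the complete metric $\delta_a^{-2}g_0$. On each ball $B_{g_0}(x,\delta_a(x)/2)$ it is uniformly bi-Lipschitz to a Euclidean unit ball. Hence balls of radius $R$ contain at most $e^{C(R+1)}$ points of any fiber. By \eqref{e:qh}, we can take for $\zeta_i$ a cutoff between the balls of radii $C\ell$ and $C\ell+1$ about the base point. On its support $\delta_a\ge e^{-C\ell}$, provided the same holds at the base point, and the other $a$ are not needed. This gives (a).
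\end{proof}

\begin{proof}[Proof of Proposition \ref{p:stretch}]
Let $\ell\ge D_0$ be large, and let $g_1\ge g_0$ be a $C^{2,\alpha}$ metric with $\dist_{g_1}(A,B)>\ell$. We find $g_2\ge g_1$ with
\begin{equation}\label{e:double}
\dist_{g_2}(A,B)>2\ell,\qquad R^\mu(g_2)\ge R^\mu(g_1)-C/\ell,
\end{equation}
where $C=C(M,g_0)$. Apply Lemma \ref{l:cover} to the length $4\ell$, and let $G=e^{C\ell}\ge\ell$ bound all the quantities there.

Suppose that $g\ge g_1$ and $\dist_g(A,B)>\ell'$, where $\ell\le\ell'\le2\ell$. Choose smooth functions $\rho'$ and $\rho_1$ on $\tilde M$ that are $1$-Lipschitz for $g$ and $g_1$, vanish on $A$, and equal $\ell'$ and $\ell$ on $B$, respectively. Pull back $\rho=(1-2\eta)\rho'+8\eta\rho_1$ by the based maps $Y_i\to\tilde M$. Apply Lemma \ref{l:local} on each $Y_i$ in turn; its hypotheses persist as the metric increases. Call the result $g'$.

A path from $A$ to $B$ of $g'$-length at most $3\ell$ extends to a path from $o$ of $g_0$-length at most $4\ell$. So it lifts into some $\{\zeta_i=1\}$, and the function $u$ from that step shows that its $g'$-length is at least
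\[(1-2\eta)\ell'+8\eta\ell-\pi\eta\ell\ge\ell'+(4-\pi)\eta\ell .\]
Thus $\dist_{g'}(A,B)>\ell'+\eta\ell/2$. After at most $3/\eta$ such rounds the distance exceeds $2\ell$. The traces in \eqref{e:loss} telescope, so the total loss is at most $nC_*\ell^{-2}\log G+3G^{-5}\le C/\ell$. This proves \eqref{e:double}.

Now fix a large $\ell_0$ with $2C/\ell_0<\lambda$, and put $B=\tilde M\setminus B_{g_0}(o,D_0+\ell_0+1)$. Apply \eqref{e:double} with $\ell=\ell_0,2\ell_0,4\ell_0,\dots$ finitely many times, and approximate the last metric in $C^2$ by a smooth one.
\end{proof}

We say that a subset of $M$ has \emph{finite image} if the fundamental group of each of its components has finite image in $\pi_1(M)$.

\begin{coro}\label{c:bands}
There is an integer $N$ such that for every $\delta>0$ there are a metric $g$ and smooth functions $f,\rho_1,\dots,\rho_N$ on $M$ with $R_f>\lambda$ and $|d\rho_j|\le\delta$, such that the sets $\{\rho_j=0\}$ cover $M$ and each $\{\rho_j<1\}$ has finite image.
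\end{coro}

\begin{proof}
Choose $N$ so that each fiber of $\tilde M\to M$ has fewer than $N$ points outside $B$. Fix smooth $\beta_1,\dots,\beta_N\ge0$ with disjoint supports in $(0,1)$, and points $c_j$ with $\beta_j(c_j)=1$. Proposition \ref{p:stretch} gives $g$, $f$ and a smooth $\rho:\tilde M\to[0,1]$ with $\rho=1$ on $A$, $\rho=0$ on $B$ and $|d\rho|\le1/L$. Put $\rho_j(x)=\sum_{\tilde x}\beta_j(\rho(\tilde x))$, summed over the lifts of $x$. For large $L$ we have $|d\rho_j|\le\delta$. By the choice of $N$, some $\rho_j$ vanishes at each point. Over $\{\rho_j<1\}$ the function $\rho$ omits the value $c_j$. So $\{\rho>c_j\}$ is a subcovering there with finite nonempty fibers, and the image is finite.
\end{proof}

\section{Main Theorem: cells with finite fundamental group}\label{s:main}

Two more lemmas are proved in Appendix \ref{s:tech}. The first adds one wall to a system, and the second removes the weight.

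\begin{lemm}[Wall insertion lemma]\label{l:wall}
Let $(M^n,g)$ be closed and connected, $3\le n\le7$, with a wall system. Let $f,\rho$ be adapted, with $R_f\ge\lambda$ and $|d\rho|\le\sqrt\eps/100$. Then there are $(\hat M,\hat g)$, a smooth map $c:\hat M\to M$ homotopic to a diffeomorphism, and a compact domain $\Omega\subset\hat M$, such that:
\begin{enumerate}
\item[(a)] $\partial\Omega$ and the preimages of the old walls form a wall system, and $R_{\hat f}\ge\lambda-4\eps$ for some adapted $\hat f$;
\item[(b)] $\{\rho\circ c\le0\}\subset\operatorname{int}\Omega$ and $\Omega\subset\{\rho\circ c<1\}$;
\item[(c)] if $v$ is adapted, then so is $v\circ c$, and $\sup|d(v\circ c)|\le\sup|dv|$.
\end{enumerate}
\end{lemm}

\begin{lemm}\label{l:conf}
If a closed manifold has a wall system and an adapted $f$ with $R_f>0$, then the same hypersurfaces form a wall system for a PSC metric.
\end{lemm}

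\begin{proof}[Proof of Theorem \ref{t:main}]
If $\pi_1(M)$ is finite we use no walls, so assume it is infinite.

\textbf{Step I}. \emph{Cells with finite image.} Take $N$ from Corollary \ref{c:bands}, and put $\eps=\lambda/8N$ and $\delta=\sqrt\eps/100$. Starting with no walls, apply Lemma \ref{l:wall} to $\rho_1,\dots,\rho_N$ in turn, pulling back all functions and domains each time. Then apply Lemma \ref{l:conf}. We get a PSC metric on $M$ with walls $\partial\Omega_j$, where the interiors of the $\Omega_j$ cover $M$ and have finite image. A cell that meets $\operatorname{int}\Omega_j$ misses $\partial\Omega_j$, so it lies in $\operatorname{int}\Omega_j$. Hence all cells have finite image.

Each $\Sigma_I$ is PSC. So there are no cells of dimension below $2$, and those of dimension $2$ are spheres.

The next two steps use the following \emph{replacement}. Let $F\subset\Sigma_I$ be a cell of codimension $k=|I|\ge1$. Let $W$ be a PSC cobordism from $\Sigma_I$ to a manifold $\Sigma_I'$. Suppose it is a product near its ends, and also the product with an interval outside a compact subset of $F$. Put a neck from Lemma \ref{l:neck} around $\Sigma_I$, and replace
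\begin{equation}\label{e:replace}
\Sigma_I\times D\qquad\text{by}\qquad(W\times Q)\cup(\Sigma_I'\times D),
\end{equation}
with the product metrics. If the neck has small enough curvature, the result is PSC. The walls indexed by $I$ continue as the preimages of the coordinate hyperplanes, and the other walls meet only the product part of $W$. So we again have a wall system.

\textbf{Step II}. \emph{Cells of dimension $3$.} Such a cell $F$ is the interior of a compact PSC manifold with product boundary consisting of spheres. Capping these gives a closed PSC manifold $\hat F$, which is a connected sum of space forms and copies of $\SS^2\times\SS^1$.

The space of PSC metrics on $\hat F$ is connected \cite{BK}. By Chernysh's theorems \cite{EF}, requiring the metrics to be standard on finitely many balls does not change the weak homotopy type of this space. Nor does moving the boundary metric on the complement of the balls along a PSC isotopy. So the PSC metrics on $F$ with the given product boundary form a connected space. By the connected sum construction \cite{GL}, one of them contains long necks $S\times(-T,T)$, with $S\approx\SS^2$, that cut $F$ into punctured space forms. An isotopy to this metric gives a PSC cylinder $W$, and we apply \eqref{e:replace}. The topology of the system does not change.

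After lengthening, each $S$ has a neighborhood $S\times(-T,T)^{1+k}$. Apply Lemma \ref{l:neck} in $\RR^{1+k}$ and add the wall $S\times Q$. The new cells on or inside it are products of $S$ with contractible sets. The rest of $F$ falls into punctured space forms. Each larger adjacent cell loses a dent along its boundary and keeps its homotopy type. Once all the original $3$-dimensional cells are treated, every cell of dimension at most $3$ has finite fundamental group, and every cell has finite image.

\textbf{Step III}. \emph{Cells of dimension at least $4$.} We treat them in order of increasing dimension. For such a cell $F$, the kernel of $\pi_1(F)\to\pi_1(M)$ has finite index, so it is finitely generated. Represent a generator by an embedded circle $\gamma\subset F$. Its normal bundle in $F$ is trivial of rank at least $3$, so its framings realize both framings of $\gamma$ in the ambient manifold. As $\gamma$ is null-homotopic there, one of them makes the ambient surgery a connected sum with $\SS^2\times\SS^{n-2}$.

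If $F$ is open in the ambient manifold, perform this surgery by \cite{GL}. Otherwise let $W$ be the trace of the surgery on $\gamma\subset\Sigma_I$. The codimension is at least $3$, so $W$ has a PSC metric that is a product near its ends and away from $\gamma$ \cite{Ga,Wa}. Apply \eqref{e:replace}. Since $W\times D$ is the trace of the surgery on $\gamma\times\{0\}\subset\Sigma_I\times D$, this is the desired ambient surgery.

The group $\pi_1(F)$ is divided by the normal closure of $\gamma$. Up to homotopy, each larger adjacent cell has $2$-cells attached along copies of $\gamma$. All other cells are unchanged, and so are all images in $\pi_1(M)$. After finitely many steps we have a PSC wall system on $M\#r(\SS^2\times\SS^{n-2})$ with the asserted properties. This proves (b).

\textbf{Step IV}. \emph{Removing the summands when $n\ge5$.} It suffices to keep these properties through the surgery on the sphere $S=\SS^2\times\{\mathrm{pt}\}$ in one summand. Isotope $S$ to be transverse to all $\Sigma_I$ and vertical, with its framing independent of $t_j$ in each collar. The walls cut out a pattern of curves $C_j$ in $S$.

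\begin{claim}
The $C_j$ extend to surfaces in $B^3$, and further closed surfaces can be added in the interior, all bounding domains and in general position, so that each cell of the resulting pattern is either an open collar on a cell of $S$, or contractible and disjoint from $S$.
\end{claim}

\begin{proof}
Extend defining functions of the $C_j$ generically to $B^3$, radially near $\{|x|\ge\frac12\}$. Triangulate $B^3$ so that their zero sets and $K=\{|x|\le\frac12\}$ are full subcomplexes. For each vertex $v\in K$, with barycentric coordinate $b_v$, add the surface $\{b_v=\frac1{10}\}$. Where several of these meet, their $b_v$ are coordinates of a local product structure that respects all subcomplexes. So the pattern is in general position, and in dimension $3$ it can be smoothed.

The set where all these $b_v$ are less than $\frac1{10}$ is the complement of a regular neighborhood of $K$. Its cells are collars. On any other cell, the vertices of $K$ with $b_v\ge\frac1{10}$ span a simplex $\Delta$. Forgetting their coordinates is a map with convex fibers into the cone over the link of $\Delta$.

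If one of these coordinates exceeds $\frac1{10}$, the constraints from the added surfaces describe a star-shaped neighborhood of the cone point. The original surfaces cut it into pieces homotopy equivalent to orthants. If all of them equal $\frac1{10}$, the constraints describe the link minus a regular neighborhood of its intersection with $K$. This is empty unless $\Delta\subset\partial K$, and then it is an open hemisphere. The original surfaces are transverse to $\partial K$, so they again cut it into contractible pieces.
\end{proof}

Using compatible collars, choose a metric on $B^3$ for which this pattern is a wall system and which is the product $g|_S+dr^2$ near the boundary. Now recall the surgery construction of \cite{GL}. One first passes to a hypersurface in $M\times\RR$, defined by a curve in terms of the distance to $S$, that ends in a cylinder over a thin normal sphere bundle. One then deforms the metric of that bundle linearly, along a long cylinder, to $g|_S+\epsilon^2g_{\SS^{n-3}}$. Both steps preserve PSC because $n-3\ge2$. Inside the $j$th collar, both are the product of the same construction for $C_j\subset\Sigma_j$ with the $t_j$-interval. So for small $\epsilon$ we can glue in the Riemannian product $B^3\times\SS^{n-3}(\epsilon)$ and obtain a PSC wall system on the surgered manifold.

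Each old cell loses a neighborhood of a submanifold of codimension $n-2\ge3$ and gains a collar, so it keeps its fundamental group. Each new cell is the product of a contractible set with $\SS^{n-3}$, so it is simply connected. The ambient fundamental group is unchanged. This proves (a).
\end{proof}

\section{Proof of Theorem \ref{t:4d}}\label{s:4d}

Apply Proposition \ref{p:4d} to the wall system on $M\#r(\SS^2\times\SS^2)$ given by Theorem \ref{t:main}(b). The orbifold fundamental groups of the components of $M'$ are the fundamental groups of the $4$-dimensional cells. These are finite and inject into $\pi_1(M)$. \qed

\begin{rema}\label{r:unstable}
Proposition \ref{p:4d} already applies after Step II, when the manifold is still $M$. It then gives an orbifold $M'$ whose orbifold fundamental groups have finite image in $\pi_1(M)$. Also $b_2(M')\le b_2(M)$, since $0$-surgeries preserve $b_2$ and $1$-surgeries do not decrease it \cite[Lemma A.2]{BLM}. The number $r$ counts the circles used to kill the kernels.
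\end{rema}

\appendix
\section{Technical lemmas}\label{s:tech}

\begin{proof}[Proof of Lemma \ref{l:local}]
In Steps 1--4 we fix an arbitrary $C^{2,\alpha}$ background metric $\bar g\ge g$ on $Y$. In Step 5 we choose it so that the result descends to $M$.

\textbf{Step 1}. \emph{A curvature formula} (cf.\ \cite{O3}). Let $u$ be $C^3$, with $s=|du|_{\bar g}>0$ and $e=\nabla u/s$. For a $C^2$ function $0\le\kappa<1$ put
\[l=\sqrt{1-\kappa^2},\qquad E=\kappa^2l^{-2}\,e^\flat\otimes e^\flat,\qquad P=\Div_\mu(\kappa e).\]
Let $\nabla^T$ be the gradient along the level sets of $u$. We claim that
\begin{equation}\label{e:lapse}
R^\mu(\bar g+E)-R^\mu(\bar g)\ge e(\kappa)^2+P^2+2\kappa\,e(P)+|\nabla^T\log s|^2-|\nabla^T\log(ls)|^2.
\end{equation}
Write $\bar g=s^{-2}du^2+\gamma_u$ and $\mu=e^{-f_0}du\,dV_{\gamma_u}$. Let $J$ be the second fundamental form of the level sets, and put $\mathcal E(b)=(\Div_\mu be)^2+2b\,e(\Div_\mu be)$. The Gauss equation and the variation formula for mean curvature give
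\[R^\mu(\bar g)=R_{f_0}(\gamma_u)-|\nabla^T\log s|^2-|J|^2-\mathcal E(1).\]
Passing to $\bar g+E$ keeps $\gamma_u$ and $f_0$, and multiplies $s$, $e$ and $J$ by $l$. Moreover
\[\mathcal E(b)=b^2\mathcal E(1)+2e(b^2)\Div_\mu e+e(e(b^2))-e(b)^2.\]
Since $\kappa^2+l^2=1$, we get $\mathcal E(1)-\mathcal E(l)=\mathcal E(\kappa)+e(\kappa)^2+e(l)^2$, and \eqref{e:lapse} follows. Note also that
\begin{equation}\label{e:trace}
\tr_{\bar g}g_1-\tr_{\bar g+E}g_1=\kappa^2|e|_{g_1}^2 .
\end{equation}

\textbf{Step 2}. \emph{The equation.} In this step and the next, $C$ is absolute and $G$ is large. Put
\[p=2\lceil\eta^{-2}\rceil,\qquad \eps=\frac1{\log\eta^{-5}},\qquad a=\frac{64}{\eps\ell}=\frac{6400\log G}{\ell},\]
so that $G^{-1}\le a\le G$. Choose smooth nondecreasing functions $\chi,w$ of $\zeta$ as follows.
\begin{itemize}
\item On $[\frac34,1]$: $w=\eta\ell$, and $\chi$ rises from $1-\eta^{3/4}$ to $1$ with $\chi'\le C\eta^{3/4}$.
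\item On $[\frac12,\frac34]$: $\chi=1-\eta^{3/4}$, and $w$ rises from $\eta^4$ to $\eta\ell$ with $w'\le C\eta\ell$.
\item On $[0,\frac12]$: $\chi=(1-\eta^{3/4})\vartheta^{10}$ and $w=\eta^4\vartheta^2$, where $\vartheta$ is a fixed function equal to $\zeta$ near $0$ and to $1$ near $\frac12$.
\end{itemize}
Then $|\nabla w|\le CG^2\eta$, $|\nabla\chi|\le CG$ and $\chi\le\eta^{-4}w$. Where $\zeta\le\frac34$, we also have $w|\nabla\log\chi|^2\le CG^2\eta^4$.

With $t=\chi s$, define $l$, and hence $\kappa$, by
\[l^{-2}=\Lambda(t):=(1+t^p)^{2/p}+\eta^{20}t^2 .\]
Then $\kappa/t$ is a smooth positive function of $t^2$ and $d\kappa/dt>0$. In particular $\kappa e$ and $E$ depend smoothly on $du$, also at $du=0$. Since $\Lambda\ge t^2$,
\begin{equation}\label{e:slope}
|du|_{\bar g+E}=ls\le1/\chi .
\end{equation}
The function $\phi=t\Lambda'/2\Lambda$ satisfies $0\le\phi\le1$ and $\phi\le p\kappa^2$. The second bound holds because $\Lambda-1$ is a concave function of $t^p$ that vanishes at $0$.

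Finally let $q(\kappa)=(\kappa^2+\eta^{10})^{(1-\eps)/2}$, so that
\[\tfrac12\max\{\kappa,\eta^5\}\le q\le3(\kappa+\eta^5),\qquad 0\le\kappa q'\le(1-\eps)q .\]
On $\{\zeta>0\}$ we consider the equation
\begin{equation}\label{e:pde}
\Div_\mu(\kappa e)=q(\kappa)\,m,\qquad m=a\tan z,\quad z=\frac{u-\rho}{w}\in\Big(-\frac\pi2,\frac\pi2\Big).
\end{equation}

\textbf{Step 3}. \emph{The loss of curvature.} We claim that a solution satisfies
\begin{equation}\label{e:sheet}
R^\mu(\bar g+E)-R^\mu(\bar g)\ge-\frac{96a}{\ell}\big(\tr_{\bar g}g_1-\tr_{\bar g+E}g_1\big)-CG^2\eta^{3/2}.
\end{equation}
We may assume $s>0$, by continuity and since $E=0$ on the interior of $\{s=0\}$. We have $\nabla\log(ls)=(1-\phi)\nabla\log s-\phi\nabla\log\chi$. By convexity, the last two terms of \eqref{e:lapse} add up to at least $-\phi|\nabla\log\chi|^2$. Completing the square in $e(\kappa)$, we see that the left side of \eqref{e:sheet} is at least
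\begin{equation}\label{e:three}
\eps q^2m^2+\frac{2\kappa q}{w}\Big(a+\frac{m^2}a\Big)\Xi-\phi|\nabla\log\chi|^2,\qquad \Xi=s-e(\rho)-z\,e(w).
\end{equation}

\emph{Case (i): $s\le2$ and $t\le1-\eta$.} Here $t^p\le\eta^{20}t^2$, so $\kappa\le4\eta^{10}\chi$ and $\kappa/w\le4\eta^6$. Also $\Xi\ge-2$. Since $\eps aq\ge32\eta^5/\ell\ge16\eta^6$, the terms containing $m^2$ have nonnegative sum. The others are at least $-Ca\eta^6-Cp\eta^{20}G^2\ge-\eta^2$.

\emph{Case (ii): not (i), and $\zeta\ge\frac34$.} Here $s\ge1-\eta$ and $w=\eta\ell$, so
\[\Xi\ge\eta(1-8|e|_{g_1})\ge-16\eta|e|_{g_1}^2 .\]
Since $|e|_{g_1}\le1$ and $32\kappa/(a\ell)=\eps\kappa/2\le\eps q$, the terms containing $m^2$ again have nonnegative sum. The others are at least $-96a\ell^{-1}(\kappa^2|e|_{g_1}^2+\eta^5)-CG^2\eta^{3/2}$. Now use \eqref{e:trace}.

\emph{Case (iii): not (i), and $\zeta<\frac34$.} Here $\chi\le1-\eta^{3/4}$, so $s\ge1+\frac12\eta^{3/4}$ and $\Xi\ge\frac14\eta^{3/4}$. Thus \eqref{e:three} is at least
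\[\frac{\kappa^2}{w}\Big(\tfrac14a\eta^{3/4}-CpG^2\eta^4\Big)\ge0 .\]
This proves \eqref{e:sheet}.

\textbf{Step 4}. \emph{Solving the equation.} Measure balls and norms with a fixed smooth metric. We show that \eqref{e:pde} has a unique solution, that $E$ extended by zero is $C^{2,\alpha}$ on $Y$, and that for each small $r>0$ and each $y\in\supp\zeta$,
\begin{equation}\label{e:apriori}
\|E\|_{C^{2,\alpha}(B_r(y))}\ \text{ is bounded in terms of }\ \|\bar g\|_{C^{2,\alpha}(B_{2r}(y))}.
\end{equation}
Constants may now depend on $r$, on the data of the lemma, and on this norm of $\bar g$.

We first prove the estimate. Let $y_0\in B_r(y)$ with $\zeta_0=\zeta(y_0)>0$. On a ball of radius $c\zeta_0$ about $y_0$ we have $\chi\asymp\zeta_0^{10}$ and $w\asymp\zeta_0^2$. Choose $\psi\ge0$ there, vanishing at $y_0$, larger than $\pi$ on the boundary, with $|\nabla^j\psi|\le C\zeta_0^{-j}$. At a maximum of $z-\psi$, the function $u$ is touched from above by $\rho+w(\psi+\mathrm{const})$, whose first two derivatives are bounded. By ellipticity, $qm\le C(\chi+|\nabla\chi|)$ at that point. The same argument applies to $-z$, so
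\begin{equation}\label{e:z}
|\tan z|\le C\zeta^9 .
\end{equation}

Rescale the ball of radius $c\zeta_0^6$ about $y_0$ by the factor $\zeta_0^{-6}$. Put $\tilde u=\zeta_0^4(u-\rho(y_0))$, $\tilde\rho=\zeta_0^4(\rho-\rho(y_0))$, $\tilde\chi=\chi/\zeta_0^{10}$ and $\tilde w=w/\zeta_0^2$. In the rescaled metric $t=\tilde\chi|d\tilde u|$, and \eqref{e:pde} becomes
\begin{equation}\label{e:scaled}
\Div_\mu(\kappa e)=a\,q(\kappa)\,\zeta_0^6\tan\frac{\tilde u-\tilde\rho}{\zeta_0^6\tilde w}.
\end{equation}
Here $\tilde\chi$ and $\tilde w$ are comparable to $1$ with bounded derivatives, and $\tilde u=O(\zeta_0^{10})$. All derivatives of $\tilde\rho$ are $O(\zeta_0^{10})$ as well.

We bound $s=|d\tilde u|$ by a maximum principle argument, as in \cite{O3}. For large $t$, $\kappa$ is a smooth function of $1/t$ with $\kappa=1-O(t^{-2})$. So where $s$ is large, dividing \eqref{e:scaled} by $\kappa$ gives
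\[\mathcal F^{ij}\tilde u_{ij}=\mathcal B(x,\tilde u,d\tilde u),\qquad \mathcal F^{ij}=s^{-1}(\bar g^{ij}-e^ie^j)+b(x,s)e^ie^j .\]
Here $b>0$ and $b+|b_x|+s|b_s|\le Cs^{-3}$. By \eqref{e:z}, $|\mathcal B|+|\mathcal B_x|+s|\mathcal B_{d\tilde u}|\le C$ and $\mathcal B_{\tilde u}\ge c>0$. Differentiate along $e$. Use $\nabla^2\tilde u(e,\cdot)=ds$, and use the equation itself to bound $s^{-1}(\Delta\tilde u-\tilde u_{ee})$. With the Ricci identity this gives
\[\mathcal F^{ij}s_{ij}\ge cs-C(1+|\nabla\log s|^2).\]
Let $\xi$ be a cutoff function. At a maximum of $\xi^2s$ where $s$ is large, $|\nabla\log s|\le C/\xi$ and $\mathcal F^{ij}s_{ij}\le C/\xi^2$. Hence $\xi^2s\le C$.

The equation is now uniformly elliptic, so $d\tilde u$ has interior H\"older bounds \cite[Theorem 13.1]{GT}. View \eqref{e:scaled} as a linear equation with right side $\beta(\tilde u-\tilde\rho)$, where $\beta=aq\tan z/(z\tilde w)$. Its coefficients have bounded H\"older norms; for $\beta$ this uses $|z||\nabla z|\le C\zeta_0^3$. Repeated Schauder estimates give $\|\tilde u\|_{C^{3,\alpha}}\le C\zeta_0^{10}$ on a smaller ball. As $E$ vanishes quadratically in $\tilde\chi\,d\tilde u$, scaling back gives
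\[|\nabla^jE|\le C\zeta_0^{20-6j}\quad(j\le2),\qquad[\nabla^2E]_\alpha\le C\zeta_0^{8-6\alpha}\]
on a ball of radius $c\zeta_0^6$. This implies \eqref{e:apriori}, and shows that the $2$-jet of $E$ vanishes on $\{\zeta=0\}$.

For existence, embed a neighborhood of $\supp\zeta$ in a closed manifold, extend the data, and replace $\zeta$ by $\tau+(1-\tau)\zeta$ with $\tau>0$. If $\rho$ is replaced by $\theta\rho$, then $u=0$ is a solution for $\theta=0$. The linearization is invertible because the right side of \eqref{e:pde} is strictly increasing in $u$. So the estimates above allow us to continue the solution to $\theta=1$, and then to let $\tau\to0$. Two solutions agree at the boundary of $\{\zeta>0\}$, where $w\to0$, so they coincide by the maximum principle.

\textbf{Step 5}. \emph{Descending to $M$.} For a $C^{2,\alpha}$ symmetric tensor $E\ge0$ on $Y$ supported in $\supp\zeta$, define
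\[\bar g_E(y)=g+\sum_{y'<y}E(y').\]
The sum is over the earlier points of the fiber of $y$, with tangent spaces identified through $M$. Let $\mathcal T(E)$ be the tensor given by Step 4 for the background $\bar g_E$.

For $y,y'\in\supp\zeta$, write $y'\prec y$ if $y'$ precedes, in its fiber, some point of $B_{3r}(y)$. There are $r_1$ and $N_1$ such that each $r_1$-ball in $M$ centered in the image of $\supp\zeta$ is evenly covered, with at most $N_1$ sheets meeting $\supp\zeta$. Fix $r<r_1/(3N_1+3)$. A $\prec$-chain of $N_1+1$ points would lie over one such ball and on distinct sheets, so there is none. Let $j(y)\le N_1$ be the largest length of a chain descending from $y$.

On $B_{2r}(y)$, the metric $\bar g_E$ involves $E$ only near points $y'$ with $j(y')<j(y)$. So by \eqref{e:apriori} we can choose constants $K_1\le K_2\le\cdots$ successively such that $\mathcal T$ preserves the set
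\[\{E:\ \|E\|_{C^{2,\alpha}(B_r(y))}\le K_{j(y)}\text{ for all }y\in\supp\zeta\}.\]
This set is convex, and compact in $C^2$. On it $\mathcal T$ is continuous, by the estimates and the uniqueness in Step 4. Schauder's theorem gives a fixed point $E$.

Let $g'$ be $g$ plus the sum of $E$ over the fibers. Near any point of $M$, it arises from $g$ by adding the sheets in increasing order, and each addition satisfies \eqref{e:sheet} for the metric reached so far. At most $G$ sheets contribute at the point, and $CG^3\eta^{3/2}\le G^{-6}\eta$. This proves \eqref{e:loss}. The bounds on $u$ follow from $w\le\eta\ell$, from \eqref{e:slope}, and from $g'\ge\bar g_E+E$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:wall}]
Let $M_T$ be $M$ with all collars lengthened to $(-T,T)$. The data $g,f,\rho$ have geometry bounded independently of $T$.

\textbf{Step 1}. \emph{A $\mu$-bubble.} Smoothly truncate $\sqrt\eps\tan(3\pi(\frac12-x))$ to a nonincreasing function $h_0$ that equals a large constant $K$ for $x\le\frac13$ and $-K$ for $x\ge\frac23$, with $|h_0'|\le10(h_0^2+\eps)/\sqrt\eps$. For $0<b<\sqrt\eps$, the adapted function $h=h_0(\rho)+b$ satisfies
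\begin{equation}\label{e:h}
2|\nabla h|\le h^2+\eps .
\end{equation}
Let $\Omega\subset M_T$ minimize $\int_{\partial\Omega}e^{-f}-\int_\Omega he^{-f}$. Adding a ball $B$ of small fixed radius increases the weighted perimeter by at most $C\operatorname{vol}(B\setminus\Omega)$, by the divergence theorem for a radial vector field. The same applies to removing a ball. So for $K$ large, independently of $T$,
\begin{equation}\label{e:confine}
\{\rho\le\tfrac14\}\subset\Omega\subset\{\rho\le\tfrac34\}.
\end{equation}
Since $n\le7$, the boundary $\Sigma=\partial\Omega$ is smooth, and convergent sequences of minimizers converge smoothly \cite{Ma}. In particular $\Sigma$ has uniformly bounded geometry and a tubular neighborhood of uniform size.

For a domain $U$ with outward normal $\nu$ and mean curvature $H$, and for $\varphi=\psi e^{-f/2}$, integration by parts gives
\begin{align*}
\mathcal Q_U(\varphi)&:=\int_U(4|\nabla\varphi|^2+R\varphi^2)+2\int_{\partial U}H\varphi^2\\
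&=\int_U(4|\nabla\psi|^2+R_f\psi^2)e^{-f}+2\int_{\partial U}(H-\partial_\nu f)\psi^2e^{-f}.
\end{align*}
We claim that, as quadratic forms on $L^2$,
\begin{equation}\label{e:forms}
\mathcal Q_\Omega\ge\lambda-\eps,\qquad\mathcal Q_{M_T\setminus\Omega}\ge\lambda-\eps,\qquad\mathcal Q_\Sigma\ge\lambda-\eps ,
\end{equation}
where $\mathcal Q_\Sigma$ is formed with the induced metric.

On $\Sigma$ we have $H-\partial_\nu f=h$. Stability and the Gauss equation give
\[\int_\Sigma(2|\nabla\psi|^2+R^\Sigma_f\psi^2)e^{-f}\ge\int_\Sigma(R_f+h^2-2|\nabla h|)\psi^2e^{-f},\]
which with \eqref{e:h} proves the third bound. For the first, let $v\ge0$ be Lipschitz. Comparing $\Omega$ with $\Omega\setminus\{v>t\}$ and integrating in $t$ gives $\int_\Sigma ve^{-f}\le\int_\Omega(|\nabla v|+hv)e^{-f}$. With $v=\max\{-h,0\}\psi^2$ this yields
\[-2\int_\Sigma h\psi^2e^{-f}\le\int_{\Omega\cap\{h<0\}}\big(4|\nabla\psi|^2+(2|\nabla h|-h^2)\psi^2\big)e^{-f},\]
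and \eqref{e:h} applies again. The second bound follows by replacing $h$ with $-h$.

\textbf{Step 2}. \emph{Making it vertical.} As $T\to\infty$, the pointed limits of $M_T$ are the finitely many spaces $F_\infty\times\RR^k$. Here $F_\infty$ is a cell of codimension $k$ with its collars made infinitely long. These spaces have polynomial volume growth, and $f,h$ are bounded and $\RR^k$-invariant on them.

On such a space, let $U,U'$ be minimizers under compact perturbations for parameters $b<b'$. Let $V(r)$ be the weighted volume of $D_r=(U\setminus U')\cap B_r$. Compare $U$ with $U\setminus D_r$ and $U'$ with $U'\cup D_r$, and add. By submodularity of perimeter, $(b'-b)V\le2V'$ almost everywhere. Polynomial growth forces $V\equiv0$, so $U\subset U'$.

It follows that the symmetric differences of two minimizers with the same parameter are disjoint for different parameters. Hence for all but countably many $b$, each limit space has at most one minimizer, which is then $\RR^k$-invariant. Fix such a $b$. For each fixed $L$, the function $\langle\nu,\partial_{t_j}\rangle$ tends to $0$ with all derivatives on $\Sigma\cap\{|t_j|\le L+3\}$, uniformly as $T\to\infty$.

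Choose a nondecreasing $\vartheta$ with $\vartheta(t)=0$ for $|t|\le L+1$ and $\vartheta(t)=t$ for $|t|\ge L+2$. Replace $\Omega$ by its preimage under the commuting maps $(y,t_j)\mapsto(y,\vartheta(t_j))$. The new boundary is vertical for $|t_j|\le L+1$. It is a normal graph over the old one, tending to zero in $C^\infty$ as $T\to\infty$. By the trace inequality, the forms in \eqref{e:forms} change by $o(1)\|\varphi\|_{H^1}^2$, and they control the $H^1$ norm up to a multiple of the $L^2$ norm. So for large $T$ they are at least $\lambda-2\eps$.

\textbf{Step 3}. \emph{The new collar.} Insert the cylinder \eqref{e:insert} along $\Sigma$, and call the result $(\hat M,\hat g)$. On the two layers $L\le|\tau|\le L+\sigma$ we have $R_{\hat g}=-2r''H+O(1)$. As $\sigma\to0$, this produces exactly the boundary terms of $\mathcal Q_\Omega$ and $\mathcal Q_{M_T\setminus\Omega}$. The error is $O(\sqrt\sigma)\|\varphi\|_{H^1}^2$, by the trace inequality. On the cylinder we apply the bound for $\mathcal Q_\Sigma$ to each slice. Thus $\mathcal Q_{\hat M}\ge\lambda-3\eps$ for a small $\sigma$ independent of $L$ and $T$.

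Let $c$ be the collapse followed by the identification of $M_T$ with $M$, and let the new wall be $\{\tau=0\}$. Then (c) is clear, and (b) follows from \eqref{e:confine}. All collars have half-length at least $L$.

\textbf{Step 4}. \emph{An adapted weight.} Let $\varphi>0$ be the first eigenfunction of $-4\Delta+R$ on $\hat M$, and put $f_0=-2\log\varphi$. Then $R_{f_0}\ge\lambda-3\eps$. By the Harnack and Schauder estimates, $|\nabla f_0|+|\nabla^2f_0|\le C$ independently of $L$ and $T$.

In one collar, with coordinates $(y,t)$, set
\[f_1(y,t)=\int f_0(y,t+\beta(t)\xi)\,\omega(\xi)\,d\xi,\qquad f_2(y,t)=f_1(y,\vartheta_1(t)),\]
where $\omega$ is a mollifier. Given $\delta>0$, choose $\vartheta_1$ to be zero on $[-1,1]$ and the identity outside a compact interval, with $0\le\vartheta_1'\le1+\delta$ and $|\vartheta_1''|\le\delta$. Choose $\beta\ge0$ with compact support, equal to $1/\delta$ on that interval, with $|\beta'|+|\beta''|\le\delta$. All this fits in the collar if $L$ is large.

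Since $R_f$ is concave in $f$, we have $R_{f_1}\ge\lambda-3\eps-C\delta$. Where $\beta=1/\delta$, we also have $|\partial_t^2f_1|\le C\delta$. Therefore
\[R_{f_2}=R_{f_1}+2(\vartheta_1'^2-1)\partial_t^2f_1+2\vartheta_1''\partial_tf_1+(1-\vartheta_1'^2)(\partial_tf_1)^2\ge\lambda-3\eps-C\delta,\]
where $f_1$ and $R_{f_1}$ are evaluated at $(y,\vartheta_1(t))$. The function $f_2$ is independent of $t$ for $|t|\le1$ and satisfies derivative bounds of the same kind. The operation preserves independence of the other collar coordinates. So we treat the collars in turn, choosing first $\delta$, then $L$, then $T$. This gives $\hat f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:conf}]
Each nonempty $\Sigma_I$ has $R_f>0$. In dimension at most $1$ this fails at a maximum of $f$. So at most $n-2$ collars overlap.

Lengthen the collars to $(-T,T)$. Let $\beta:\RR\to[0,1]$ be smooth, supported in $(-1,1)$ and equal to $1$ near $0$. Put $\beta_j=\beta(t_j/T)$, extended by zero, and
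\[\phi=-\frac{f}{n-1-\sum_j\beta_j},\qquad g'=e^{2\phi}\Big(g-\sum_j(1-e^{-2\beta_j\phi})\,dt_j^2\Big).\]
Near $\Sigma_j$, the coefficient of $dt_j^2$ is $1$ and nothing depends on $t_j$. So the $\Sigma_j$ form a wall system for $g'$.

Consider the region lying in exactly the collars indexed by $I$. There $g=g_F+\sum_Idt_j^2$ with $d=\dim F\ge2$, and
\[g'=e^{2\phi}g_F+\sum_Ie^{2\theta_j\phi}dt_j^2,\qquad\theta_j=1-\beta_j .\]
With $\Theta=\sum_I\theta_j$ we have $f=-(d-1+\Theta)\phi$. All $t_j$-derivatives are $O(1/T)$, so the conformal and warped product formulas give
\begin{align*}
e^{2\phi}R_{g'}&=R_{g_F}+2\Delta f-\Big((d-1)(d-2)+2(d-2)\Theta+\Theta^2+\sum_I\theta_j^2\Big)|\nabla\phi|^2+O(1/T)\\
&=R_f+\Big(d-1+2\Theta-\sum_I\theta_j^2\Big)|\nabla\phi|^2+O(1/T).
\end{align*}
This is positive for large $T$.
\end{proof}

\begin{thebibliography}{MWXYZ}

\bibitem[BK]{BK} R.~H. Bamler and B.~Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

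\bibitem[BLM]{BLM} R.~H. Bamler, C.~Li and C.~Mantoulidis, \emph{Decomposing 4-manifolds with positive scalar curvature}, arXiv:2206.09335.

\bibitem[CL]{CL} O.~Chodosh and C.~Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. \textbf{199} (2024).

\bibitem[CLL]{CLL} O.~Chodosh, C.~Li and Y.~Liokumovich, \emph{Classifying sufficiently connected PSC manifolds in 4 and 5 dimensions}, Geom. Topol. \textbf{27} (2023).

\bibitem[EF]{EF} J.~Ebert and G.~Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex. \textbf{27} (2021).

\bibitem[Ga]{Ga} P.~Gajer, \emph{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom. \textbf{5} (1987).

\bibitem[GT]{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

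\bibitem[Gr]{Gr} M.~Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, World Scientific, 2023.

\bibitem[GL]{GL} M.~Gromov and H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980).

\bibitem[MWXYZ]{MWXYZ} Q.~Ma, J.~Wang, Z.~Xie, G.~Yu and B.~Zhu, \emph{Positive scalar curvature and higher $\widehat A$-genera}, arXiv:2612.11678.

\bibitem[Ma]{Ma} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[O1]{O1} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, September 2026, github.com/openai/math.

\bibitem[O3]{O3} OpenAI, \emph{Spectral scalar curvature and uniform Urysohn width}, preprint, October 2026, github.com/openai/math.

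\bibitem[SY1]{SY} R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979).

\bibitem[SY2]{SY2} R.~Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981).

\bibitem[Wa]{Wa} M.~Walsh, \emph{Metrics of positive scalar curvature and generalised Morse functions, Part I}, Mem. Amer. Math. Soc. \textbf{209} (2011).

\end{thebibliography}

\end{document}
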